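\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\av}[1]{[\![#1]\!]}
\newcommand{\1}{\mathbf 1}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dv}{\operatorname{div}}

\title{Large deviations of the Kawasaki dynamics with phase coexistence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the nearest-neighbor Kawasaki dynamics of the Ising lattice gas in the diffusive scaling. We prove that the density and the current satisfy a full large deviation principle, with the rate function of macroscopic fluctuation theory, also when two phases coexist. The result holds at every non-critical temperature in dimension two. In higher dimensions it holds above the critical temperature and at all sufficiently low temperatures. In addition, we obtain Varadhan's decomposition of closed forms on the coexistence line, and the continuity of the conductivity up to that line.
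\end{abstract}

\maketitle

\section{Introduction}

On large scales, a diffusive lattice gas is described by its chemical potential $\lambda(\rho)$ and its conductivity $\sigma(\rho)$. Macroscopic fluctuation theory \cite{BDGJL2, Spo} asserts that these two functions also determine the probability of every atypical evolution. In a system of linear size $N$, a density $\rho$ and a current $j$ should be observed with probability
\begin{equation}
\label{mft}
\exp\Big\{-\frac{N^d}{4}\iint \frac{|j+\sigma(\rho)\nabla\lambda(\rho)|^2}{\sigma(\rho)}\,du\,dt\Big\},
\end{equation}
times the probability of the initial profile.

For the exclusion process, this formula was established in \cite{KOV} for the density and in \cite{BDGJL1} for the current. For non-gradient systems the proofs rest on Varadhan's method \cite{Var}, which Quastel \cite{Qua1} brought to the level of large deviations. The closest earlier result is due to Bertini, Faggionato and Gabrielli \cite{BFG}. Building on Varadhan and Yau \cite{VY}, they treat lattice gases which are strongly mixing uniformly in the chemical potential. This assumption excludes phase transitions. The more recent approaches of \cite{BS, FGW} to non-gradient systems concern product measures, and the work of Rezakhanlou \cite{Rez}, which allows phase transitions, concerns the hydrodynamic limit of a gradient model. To our knowledge, \eqref{mft} has remained open for the basic model of phase separation, the Kawasaki dynamics of the Ising model below its critical temperature.

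In this article we prove \eqref{mft} for that model, with matching upper and lower bounds on all paths. In dimension two we cover every subcritical temperature, and in dimension $d\geq3$ all sufficiently low ones. We do not cover the critical point. For the remaining temperatures in $d \geq 3$, the result is conditional on a weak Poincar\'e inequality.

The main difficulty does not appear in the hydrodynamic equation. In the coexistence interval $\lambda$ is constant, so that equation does not involve the value of $\sigma$ there. A fluctuation, however, can carry a current through a mixture of phases, and its cost is governed by the conductivity of the coexisting phases themselves. We therefore need a non-gradient theory exactly on the coexistence line, where the usual input is false. In dimension two, the spectral gap of the Kawasaki dynamics can be exponentially small in the side of the box \cite{CCM}, and even the non-conservative dynamics with plus boundary conditions has no uniform gap \cite{BM}.

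Our starting point is the work of Jara \cite{Jar} on particle systems with long jumps. Its key step is a {\em moving particle lemma}: a jump of macroscopic length is decomposed into jumps of various lengths, in such a way that no bond is overused, and its cost is bounded by the Dirichlet form. We use an estimate of this kind to handle a nearest-neighbor system as if it had long jumps. It lets us use a distant region as a reservoir of particles. It also shows that the effect of adding a particle depends slowly on the place where it is added, and for functions with this property a Poincar\'e inequality survives on the coexistence line. From \cite{Jar} we also take the treatment of the Fisher information by test functions defined on jumps, followed by the Riesz representation theorem.

The article is organized as follows. Section \ref{s1} contains the model and the results. In Sections \ref{s2} and \ref{s3} we prove the upper and lower bounds, by the change of measure scheme of \cite{KOV}, postponing the main estimates. In Section \ref{s4} we prove the replacement lemma. The two-blocks estimate of \cite{GPV} fails for the density, and we prove it for the chemical potential instead. In Section \ref{s5} we prove the moving particle lemma, and we find the asymptotic cost of a long jump. The energy estimate is obtained in Section \ref{s6}.

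Sections \ref{s7} and \ref{s8} contain the main new arguments. In Section \ref{s7} we decompose closed forms in a pure phase. As in \cite{Var, FGW} we localize by conditional expectations, but on a set selected by a random growth process. In Section \ref{s8} we prove the Poincar\'e inequality mentioned above, using a discrete analogue of the Helffer--Sj\"ostrand representation \cite{HS}. In Appendix \ref{A} we verify our hypothesis on the Gibbs measures.

\section{The model}
\label{s1}

Fix $d\geq2$ and $\beta>0$. Let $\bb T_N^d=(\bb Z/N\bb Z)^d$ and $\bb T^d=(\bb R/\bb Z)^d$. A {\em bond} is a pair $b=\{x,x+e_i\}$. The energy of $\eta\in\{0,1\}^{\bb T_N^d}$ is
\[
H(\eta)=-\beta\sum_{\text{bonds }\{x,y\}}\eta_x\eta_y .
\]
We denote by $\eta^{x,y}$ the configuration with $\eta_x$ and $\eta_y$ exchanged, and we write $\nabla_{x,y}g(\eta)=g(\eta^{x,y})-g(\eta)$. The Kawasaki dynamics is generated by
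\[
L_Ng=\sum_b c_b\nabla_bg,\qquad c_b=\Upsilon(\nabla_bH),
\]
where $\Upsilon$ is a positive function with $\Upsilon(s)=e^{-s}\Upsilon(-s)$. The Metropolis and heat-bath rates are examples. These rates are invariant under the symmetries of the lattice and under $\eta\mapsto1-\eta$.

Fix $\lambda_0\in\bb R$ and $T>0$. The probability $\mu^N(\eta)\propto\exp\{-H(\eta)+\lambda_0\sum_x\eta_x\}$ is reversible. We denote by $\bb P_N$ the law on $[0,T]$ of the process generated by $N^2L_N$ and started from $\mu^N$.

\begin{remark}
We write $\mu[g]$ for the expectation of $g$, and $\|g\|$ for its norm in $L^2(\mu)$ when $\mu$ is clear. We denote by $\tau_x$ the translation by $x$, by $\Lambda_\ell$ the box $\{-\ell,\dots,\ell\}^d$, by $\eta_x^\ell$ the average of $\eta$ over $x+\Lambda_\ell$, and by $\mc F_A$ the $\sigma$-algebra of the sites in $A$. The difference between the values of $g$ at $\eta_x=1$ and at $\eta_x=0$ is $D_xg$. Configurations on the torus are identified with periodic configurations on $\bb Z^d$, and $\iint$ is the integral over $[0,T]\times\bb T^d$.
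\end{remark}

\subsection{Invariant measures}
\label{s1.1}
We recall some facts about the Gibbs measures on $\bb Z^d$, and we refer to \cite{FV} for them and for the FKG and GHS inequalities. Let $\lambda_*=-\beta d$. For a chemical potential $\lambda\neq\lambda_*$ the Gibbs measure is unique, and its density is analytic and strictly increasing in $\lambda$. At $\lambda_*$ there are a minimal and a maximal Gibbs measure, of densities $r_-$ and $r_+=1-r_-$. They coincide for $\beta<\beta_c$ and differ for $\beta>\beta_c$. Every translation invariant Gibbs measure at $\lambda_*$ is a convex combination of these two \cite{Bod}.

Thus for each $r\in(0,1)$ there is exactly one translation invariant Gibbs measure $\mu_r$ of density $r$. We call $\lambda(r)$ its chemical potential. Let $\mu_0$ and $\mu_1$ be the point masses at the empty and full configurations. The map $r\mapsto\mu_r$ is weakly continuous on $[0,1]$ and affine on $[r_-,r_+]$. The measures $\mu_r$ with $r\in\mc P=(0,r_-]\cup[r_+,1)$ are the {\em pure phases}. They are mixing under translations, they are invariant under the lattice symmetries, and they satisfy the FKG inequality.

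Under $\mu_r$, $0<r<1$, flipping one site has a bounded Radon--Nikodym derivative. We refer to this as {\em finite energy}. Exchanging two sites has derivative $e^{-\nabla_{x,y}H}$, the same for $\mu^N$ and all the $\mu_r$, and bounded in terms of $\beta$ and $d$ only.

The function
\[
q(r)=\frac{e^{\lambda(r)}}{1+e^{\lambda(r)}},\qquad q(0)=0,\quad q(1)=1,
\]
is continuous and non-decreasing, and $q(1-q)\asymp r(1-r)$. Here $\asymp$ means that the ratio is bounded above and below. A site is {\em free} if all its neighbors are empty. Given the configuration outside a set of pairwise non-adjacent sites, the variables in the set are independent, and those at free sites have mean $q(r)$.

Let $\varsigma=1/(50d)$. Our hypothesis is the following.

\begin{itemize}
\item[{\bf (M)}] For each pure phase $\mu$ there are $C,c>0$ and $\epsilon_L\to0$ such that $\Cov_\mu(\eta_0,\eta_x)\leq Ce^{-c|x|}$, and such that for every $G$ with $|G|\leq1$,
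\begin{equation}
\label{wp}
\big\|G-\mu[G|\mc F_{\Lambda_L^c}]\big\|^2\leq L^{\varsigma}\sum_{x\in\Lambda_{2L}}\|D_xG\|^2+\epsilon_L .
\end{equation}
\end{itemize}

\begin{proposition}
\label{pM}
Condition {\bf (M)} holds in each of the following cases:
\begin{itemize}
\item[i)] $\beta<\beta_c$;
\item[ii)] $d=2$ and $\beta>\beta_c$;
\item[iii)] $d\geq3$ and $\beta\geq\beta_0$, for some finite $\beta_0=\beta_0(d)$.
\end{itemize}
\end{proposition}

This is proved in Appendix \ref{A}. Until then, we assume {\bf (M)}.

The compressibility $\chi(r)=\sum_x\Cov_{\mu_r}(\eta_0,\eta_x)$ satisfies $\chi\asymp r(1-r)$ on $\mc P$. The lower bound is due to FKG. For the upper bound we may take $r\geq r_+$. By GHS, $\chi$ is non-increasing there, so $\chi\leq\chi(r_+)<\infty$. Since $\chi=dr/d\lambda$ for $\lambda\neq\lambda_*$, we also have $\chi\leq r(\lambda)-r(\lambda-1)\leq Ce^{-\lambda}$ for $\lambda\geq\lambda_*+1$.

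\subsection{Closed forms and the conductivity}
A {\em form} is a vector $\omega=(\omega_1,\dots,\omega_d)$ of functions in $L^2(\mu_r)$. We put $\omega_b=\tau_x\omega_i$ for $b=\{x,x+e_i\}$, and
\[
\langle\omega,\omega'\rangle_r=\frac12\sum_{i=1}^d\mu_r[c_{\{0,e_i\}}\omega_i\omega_i'],\qquad\|\omega\|_r^2=\langle\omega,\omega\rangle_r .
\]
Given bonds $b_1,\dots,b_m$, let $\eta^{(0)}=\eta$ and $\eta^{(l)}=(\eta^{(l-1)})^{b_l}$. The form is {\em closed} if for all such sequences
\begin{equation}
\label{closed}
\sum_{l=1}^m\omega_{b_l}(\eta^{(l-1)})=0\quad\text{a.s. on }\{\eta^{(m)}=\eta\}.
\end{equation}
Examples are the forms $\alpha^k$, $k=1,\dots,d$, and the {\em exact} forms $dg$, with $g$ local:
\[
\alpha^k_i=\delta_{ik}(\eta_0-\eta_{e_i}),\qquad(dg)_i=\sum_x\nabla_{0,e_i}\tau_xg .
\]
Let $\mc E_r$ be the closure of the set of exact forms. The following is Varadhan's decomposition. Notice that the densities $r_\pm$ are allowed.

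\begin{theorem}
\label{tC}
For $r\in\mc P$, every closed form is the sum of a linear combination of $\alpha^1,\dots,\alpha^d$ and an element of $\mc E_r$.
\end{theorem}

For $r\in\mc P$, let $h_r^k$ be the component of $\alpha^k$ orthogonal to $\mc E_r$. By symmetry, $\langle h_r^k,h_r^l\rangle_r=\sigma(r)\delta_{kl}$, where
\begin{equation}
\label{gk}
\sigma(r)=\inf_g\|\alpha^1+dg\|_r^2 .
\end{equation}
This is the variational form of the Green--Kubo conductivity \cite{Spo}. By the symmetry between particles and holes, $\sigma(r_-)=\sigma(r_+)$. For $r_-<r<r_+$ we set $\sigma(r)=\sigma(r_+)$, and we let $h^k_r$ be the form which equals $h^k_{r_\pm}$ almost surely under the mutually singular measures $\mu_{r_\pm}$. For $r=0,1$ we set $\sigma(r)=0$ and $h_r^k=0$.

\begin{proposition}
\label{pS}
The function $\sigma$ is continuous on $[0,1]$, and $\sigma(r)\asymp r(1-r)$. For every $\delta>0$ there are local functions $g_1,\dots,g_d$ such that the forms $\Xi^k=\alpha^k+dg_k$ satisfy $\|\Xi^k-h^k_r\|_r\leq\delta$ for all $r\in[0,1]$.
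\end{proposition}

Both results are proved in Section \ref{s7}. Define
\[
K(r)=\int_0^r\sigma(s)\lambda'(s)\,ds .
\]
This function is constant on $[r_-,r_+]$. Outside that interval, $K'=\sigma/\chi$ is continuous and bounded above and below. Moreover, $K$ is a Lipschitz function of $q$, with derivative $\sigma/(q(1-q))$.

\subsection{The large deviation principle}
Let $J_t^{x,i}$ be the net number of particles that have crossed from $x$ to $x+e_i$ up to time $t$. For a function $G$ and a vector field $V$ on $\bb T^d$, define
\[
\pi_t^N(G)=\frac1{N^d}\sum_xG(x/N)\eta_x(t),\qquad W_t^N(V)=\frac1{N^{d+1}}\sum_{x,i}V_i(x/N)J^{x,i}_t .
\]
We identify $\pi_t^N$ and $W_t^N$ with their sequences of Fourier coefficients, endowed with the product topology. For $\pi_t^N$ this is the usual weak topology. The path $z^N=(\pi^N,W^N)$ belongs to the corresponding Skorohod space $\mc X$.

We say that $z=(\rho,W)\in\mc X$ is {\em admissible} if $\rho_t$ is a function with values in $[0,1]$, $W_t=\int_0^tj_s\,ds$ with $j\in L^2$, $\rho_t=\rho_0-\dv W_t$, $K(\rho)\in L^2(0,T;H^1(\bb T^d))$ and
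\[
\iint\frac{|j|^2+|\nabla K(\rho)|^2}{\sigma(\rho)}<\infty .
\]
Here $0/0=0$. Take $r_0$ with $\lambda(r_0)=\lambda_0$. For admissible $z$ we define
\[
I(z)=\mc H(\rho_0)+\frac14\iint\frac{|j+\nabla K(\rho)|^2}{\sigma(\rho)},\qquad\mc H(\rho_0)=\int_{\bb T^d}\int_{r_0}^{\rho_0(u)}(\lambda(s)-\lambda_0)\,ds\,du,
\]
and otherwise $I(z)=\infty$. We can now state the main result.

\begin{theorem}
\label{t1}
Assume {\bf (M)}, which holds in the three cases of Proposition \ref{pM}. Then $I$ has compact level sets, and for every closed set $\mc C$ and every open set $\mc O$ of $\mc X$,
\begin{align*}
\limsup_{N\to\infty}N^{-d}\log\bb P_N(z^N\in\mc C)&\leq-\inf_{\mc C}I,\\
\liminf_{N\to\infty}N^{-d}\log\bb P_N(z^N\in\mc O)&\geq-\inf_{\mc O}I .
\end{align*}
\end{theorem}

For instance, if $\lambda_0=\lambda_*$ and $\rho$ stays in $[r_-,r_+]$, then $I=\iint|j|^2/(4\sigma(r_+))$. In the coexistence interval the diffusion coefficient vanishes, and a current has an exactly quadratic cost.

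\subsection{Entropy estimates}
Under $\mu^N$, the measure $\pi^N$ satisfies a large deviation principle with speed $N^d$ and rate $\mc H$. This classical fact holds at all temperatures: cutting the torus into cubes changes $H$ by a surface term, and the canonical free energy of a cube converges to a primitive of $\lambda$ (see \cite{Rue}).

Let $\bb Q_N$ be a law on trajectories with relative entropy $\Ent(\bb Q_N|\bb P_N)\leq\kappa N^d$. Let $f=f_t$ be the density with respect to $\mu^N$ of its marginal at time $t$. For a function $X(t,x,\eta)$ we write
\[
\av{X}=\int_0^T\frac1{N^d}\sum_{x\in\bb T_N^d}\mu^N[X(t,x,\cdot)]\,dt .
\]
Inside these brackets, functions on $[0,T]\times\bb T^d$ are evaluated at $(t,x/N)$. We have
\begin{equation}
\label{fisher}
\frac{N^2}2\sum_i\av{c_{\{x,x+e_i\}}(\nabla_{x,x+e_i}\sqrt f)^2}\leq\kappa .
\end{equation}
In fact, let $U_t=-N^2L_N\sqrt{f_t}/(\sqrt{f_t}+\epsilon)$. The symmetric operator $N^2L_N+U_t$ annihilates a positive function, so its largest eigenvalue is $0$. By the Feynman--Kac bound \cite[Appendix 1]{KL}, $\bb P_N[\exp\int_0^TU_t\,dt]\leq1$. The entropy inequality gives $\int_0^T\mu^N[f_tU_t]\,dt\leq\kappa N^d$, and \eqref{fisher} follows as $\epsilon\to0$.

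\section{The upper bound}
\label{s2}

\subsection{Tightness}
\begin{lemma}
\label{tight}
If $\Ent(\bb Q_N|\bb P_N)\leq\kappa N^d$, the laws of $z^N$ under $\bb Q_N$ are tight, and their limit points are carried by continuous paths.
\end{lemma}

\begin{proof}
We use the decomposition of Lyons and Zheng \cite{LZ}. Fix $V$ with $|V|\leq1$, and let $M_t$ be the martingale part of $W_t^N(V)$ under $\bb P_N$. Let $\hat M_t$ be the same martingale for the time-reversed trajectory, which also has law $\bb P_N$. The current changes sign under time reversal, so the compensators cancel:
\[
2\big(W_t^N(V)-W_s^N(V)\big)=M_t-M_s-(\hat M_{T-s}-\hat M_{T-t}).
\]
These martingales have jumps of size at most $N^{-d-1}$, at total rate at most $CN^{d+2}$. Hence $\exp\{N^d(aM_t-Ca^2t)\}$ is a supermartingale for $|a|\leq N$. By the maximal inequality, for fixed $\gamma,\delta>0$ and large $N$,
\[
\bb P_N\Big(\sup_{|t-s|\leq\delta}|W_t^N(V)-W_s^N(V)|>\gamma\Big)\leq\frac C\delta e^{-cN^d\gamma^2/\delta}.
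\]
Since $\bb Q_N(E)\leq(\kappa N^d+\log2)/\log(1/\bb P_N(E))$, the upper limit of the $\bb Q_N$-probability of this event is at most $C\kappa\delta/\gamma^2$. This settles $W^N$. By conservation of particles, each Fourier coefficient of $\pi^N_t-\pi^N_0$ is a combination of $d$ coefficients of $W_t^N$, with weights that converge as $N\to\infty$.
\end{proof}

If $z$ belongs to the support of a limit point, a diagonal argument gives a subsequence and balls $B_N$ centered at $z$, with radii tending to $0$, such that
\begin{equation}
\label{balls}
\bb Q_N(z^N\in B_N)\geq1/N .
\end{equation}
By conditioning on these balls, we will only have to deal with deterministic limits.

\subsection{Identification of the cost}
Consider the following hypothesis on a sequence $\bb Q_N$, possibly defined only along a subsequence.
\begin{itemize}
\item[{\bf (H)}] We have $\Ent(\bb Q_N|\bb P_N)\leq\kappa N^d$, and $\bb Q_N(z^N\in B_N)=1$ for balls $B_N$ that shrink to a continuous path $z=(\rho,W)$.
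\end{itemize}
In that case $0\leq\rho\leq1$, $W_0=0$ and $\rho_t=\rho_0-\dv W_t$.

\begin{theorem}[Replacement Lemma]
\label{tR}
Under {\bf (H)}, $q(\rho)\in L^2(0,T;H^1)$. For every local function $\phi$ and every continuous function $\varphi(t,u)$,
\[
\lim_{N\to\infty}\av{f\varphi\,\tau_x\phi}=\iint\varphi\,\mu_\rho[\phi].
\]
\end{theorem}

A {\em test field} $V(t,u)$ is a vector of real trigonometric polynomials with coefficients smooth in time. We write $W(V)=W_T(V_T)-\int_0^TW_t(\partial_tV_t)\,dt$. Given $\delta>0$, take $g_k$ as in Proposition \ref{pS}, and for $b=\{x,x+e_i\}$ define
\begin{align*}
A_b&=V_i(t,x/N)(\eta_x-\eta_{x+e_i})+\nabla_b\sum_{y,k}V_k(t,y/N)\tau_yg_k\\
&=\sum_kV_k(t,x/N)\,\Xi^k_b+O(1/N).
\end{align*}
This function is antisymmetric: $A_b(\eta^b)=-A_b(\eta)$. When we add the values of $A_b$ just before each jump, the terms with $g_k$ telescope. Therefore
\begin{equation}
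\label{jumps}
N^{-d-1}\sum_{\text{jumps}}A_b=W^N(V)+O(1/N).
\end{equation}

\begin{theorem}[Energy estimate]
\label{tE}
Under {\bf (H)}, $\iint|\nabla K(\rho)|^2/\sigma(\rho)\leq4\kappa$, and
\[
\limsup_{N\to\infty}\Big|\bb Q_N\Big[\int_0^TN^{1-d}\sum_bc_bA_b\,dt\Big]+\iint V\cdot\nabla K(\rho)\Big|\leq C(V)\sqrt\kappa\,\delta .
\]
\end{theorem}

These theorems are proved in Sections \ref{s4} and \ref{s6}. Accepting them, let us show that {\bf (H)} implies $I(z)\leq\kappa$. Given the initial configuration, the variable
\[
\mc M=\exp\Big\{\sum_{\text{jumps}}\frac{A_b}N-\int_0^TN^2\sum_bc_b(e^{A_b/N}-1)\,dt\Big\}
\]
has mean one under $\bb P_N$. Thus $\Ent(\bb Q_N|\bb P_N)\geq\Ent(f_0\mu^N|\mu^N)+\bb Q_N[\log\mc M]$. By the static upper bound, the first term is at least $N^d(\mc H(\rho_0)-o(1))$. In the second term we expand the exponential to second order, and we use \eqref{jumps} and the two theorems. Letting $N\to\infty$ and then $\delta\to0$, we obtain
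\[
\mc H(\rho_0)+W(V)+\iint V\cdot\nabla K(\rho)-\iint\sigma(\rho)|V|^2\leq\kappa
\]
for every test field. By the Riesz theorem, there is a field $F$ such that
\[
W(V)+\iint V\cdot\nabla K(\rho)=\iint V\cdot F,\qquad\frac14\iint\frac{|F|^2}{\sigma(\rho)}\leq\kappa-\mc H(\rho_0).
\]
Hence $z$ is admissible with $j=F-\nabla K(\rho)$, and $I(z)\leq\kappa$.

Now suppose that some events $E_N$ satisfy $\bb P_N(E_N)\geq e^{-(\kappa+o(1))N^d}$ along a subsequence. By Lemma \ref{tight}, the laws of $z^N$ under $\bb P_N(\cdot|E_N)$ are tight. Conditioning further on the balls \eqref{balls}, we obtain {\bf (H)} with any constant larger than $\kappa$. We conclude that
\begin{equation}
\label{supp}
\text{every limit point of these laws is supported on }\{I\leq\kappa\}.
\end{equation}
The upper bound follows by taking $E_N=\{z^N\in\mc C\}$.

\section{The lower bound}
\label{s3}

\subsection{Regular paths}
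We call an admissible path {\em regular} if $\rho$ takes values in a compact subset of $(0,1)$ and $F=j+\nabla K(\rho)$ satisfies $\int_0^T\|F_t\|_\infty^2\,dt<\infty$.

\begin{lemma}
\label{dense}
Every admissible path $z$ is a limit of regular paths $z_n$ with $I(z_n)\to I(z)$.
\end{lemma}

\begin{proof}
First replace $(\rho,j)$ by $\rho^\epsilon=\frac12+(1-\epsilon)(\rho-\frac12)$ and $j^\epsilon=(1-\epsilon)j$. Write $K(\rho^\epsilon)=K_\epsilon(\rho)$. Decompose $\rho=\tilde\rho+s$, where $\tilde\rho$ is the point of $[r_-,r_+]$ closest to $\rho$. Then $s$ is a Lipschitz function of $K(\rho)$, and $K_\epsilon(\rho)$ is a Lipschitz function of $s$, with $\nabla K_\epsilon(\rho)=K_\epsilon'(\rho)\nabla s$. Here and below we use that the gradient of an $H^1$ function vanishes a.e.\ on each level set. As $\epsilon\to0$, $\nabla K_\epsilon(\rho)$ converges a.e.\ to $\nabla K(\rho)$, and it is bounded by $C|\nabla K(\rho)|$. Since $\sigma(\rho^\epsilon)\geq c\sigma(\rho)$, the costs converge by dominated convergence.

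Now fix $\epsilon$, and convolve $(\rho^\epsilon,j^\epsilon)$ in space with a standard mollifier $\iota$ of radius $\delta$. The resulting path is regular. The only point to check is that
\[
\nabla K_\epsilon(\rho*\iota)=K_\epsilon'(\rho*\iota)\nabla(s*\iota)+K_\epsilon'(\rho*\iota)\nabla(\tilde\rho*\iota)
\]
converges in $L^2$ to $K_\epsilon'(\rho)\nabla s$ as $\delta\to0$. The first term has this limit, because $K_\epsilon'$ is bounded and has at most two discontinuities. The second term is zero if $r_-=r_+$.

If $r_-<r_+$, then $K_\epsilon$ is constant on $[r_--2\theta,r_++2\theta]$ for some $\theta=\theta(\epsilon)>0$. Consider a point where $\rho*\iota>r_++2\theta$, and let $B$ be the ball of radius $\delta$ around it. There $s*\iota>2\theta$, so $\{s\geq\theta\}$ fills at least a fraction $c\theta$ of $B$. Notice that $\tilde\rho=r_+$ on $\{s>0\}$. Applying the Poincar\'e inequality in $B$ to $\min\{s^+,\theta\}$, we get
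\[
|\nabla(\tilde\rho*\iota)|\leq\frac C\delta\,\frac{|\{s\leq0\}\cap B|}{|B|}\leq\frac C{\theta^2|B|}\int_B|\nabla s|\,\1\{0<s<\theta\}.
\]
The right-hand side converges in $L^2$ to a function supported on $\{s<\theta\}$. On this set, the indicator of $\{\rho*\iota>r_++2\theta\}$ tends to $0$ a.e. The product therefore tends to $0$ in $L^2$. The points where $\rho*\iota<r_--2\theta$ are treated in the same way.
\end{proof}

\subsection{The driven process}
Let $\bar z=(\bar\rho,\bar W)\in\mc O$ be regular, and let $F=\bar j+\nabla K(\bar\rho)$. By Lemma \ref{dense}, it suffices to prove the lower bound with $-I(\bar z)$ on the right-hand side. We work along a subsequence that realizes the lower limit. As $\sigma$ is only known to be continuous, we will prescribe the driven current rather than the driving field.

Let $\psi:[0,1]\to[0,1]$ be Lipschitz, with compact support in $(0,1)$, and equal to $1$ on $[r_-,r_+]$ and on the range of $\bar\rho$. Then $\psi$ is a Lipschitz function of $K$, and $\psi/\sigma$ is a continuous function of $K$. Fix $\gamma>0$, a test field $V$ with $\iint|2V-F|^2\leq\gamma^2$, and $\gamma'=\gamma/(1+\|V\|_\infty^2)$.

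The variance of $\eta_0^\ell$ is at most $\chi/|\Lambda_\ell|$, which tends to $0$ uniformly on $\mc P$. By Proposition \ref{pS}, we can therefore choose $\Xi^k$ and $\ell$ so that the local forms $\Theta^k=(\psi/\sigma)(\eta_0^\ell)\,\Xi^k$ satisfy
\begin{equation}
\label{theta}
\|\Theta^k-(\psi/\sigma)(r)\,h_r^k\|_r\leq\gamma'\qquad\text{for all }r\in[0,1].
\end{equation}
For $b=\{x,x+e_i\}$ put $E_b=\sum_kV_k(t,x/N)\Theta^k_b$. Let $\tilde{\bb P}_N$ be the law of the process with rates $N^2c_be^{E_b/N}$. We start it from $\mu^N$ conditioned on a neighborhood of $\bar\rho_0$, which shrinks so slowly that its probability is $\exp\{-N^d(\mc H(\bar\rho_0)+o(1))\}$. By Girsanov's formula,
\begin{equation}
\label{girs}
\frac1{N^d}\log\frac{d\tilde{\bb P}_N}{d\bb P_N}=\mc H(\bar\rho_0)+\int_0^T\frac1{2N^d}\sum_bc_bE_b^2\,dt+M_T+o(1),
\end{equation}
where $M$ is a $\tilde{\bb P}_N$-martingale of variance $O(N^{-d})$.

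Lemma \ref{tight} applies to $\tilde{\bb P}_N$. Take $z=(\rho,W)$ in the support of a limit point, and let $\bb Q_N$ be $\tilde{\bb P}_N$ conditioned on the balls \eqref{balls}. A centered variable of variance $O(N^{-d})$ under $\tilde{\bb P}_N$ has second moment $O(N^{1-d})$ under $\bb Q_N$. By \eqref{girs}, $\bb Q_N$ satisfies {\bf (H)}. The Replacement Lemma and \eqref{theta} then give
\begin{equation}
\label{cost}
\lim_{N\to\infty}N^{-d}\Ent(\bb Q_N|\bb P_N)=\mc H(\bar\rho_0)+\iint\frac{\psi^2}\sigma(\rho)\,|V|^2+O(\gamma).
\end{equation}

Let us identify $z$. Build $A_b$ from another test field $U$ and an arbitrary $\delta>0$. By \eqref{jumps},
\[
W^N(U)=\int_0^T\Big\{N^{1-d}\sum_bc_bA_b+N^{-d}\sum_bc_bA_bE_b\Big\}dt+M_T'+O(1/N),
\]
where $M'$ is again a $\tilde{\bb P}_N$-martingale of variance $O(N^{-d})$. We take expectations under $\bb Q_N$, apply Theorems \ref{tR} and \ref{tE}, and let $\delta\to0$. We find that $\rho_0=\bar\rho_0$ and that $z$ has the current
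\[
j=-\nabla K(\rho)+2S(\rho)V,\qquad S_{kl}(r)=\langle h_r^k,\Theta^l\rangle_r=\psi(r)\delta_{kl}+O(\gamma').
\]

We compare $z$ with $\bar z$ by the $H^{-1}$ form of Oleinik's uniqueness argument (see \cite{Jar}). Put $y=\rho-\bar\rho$ and $Y=K(\rho)-K(\bar\rho)$. Then $j-\bar j=-\nabla Y+R$, where
\[
R=2\big(S(\rho)-\psi(\rho)\big)V+\psi(\rho)(2V-F)+\big(\psi(\rho)-\psi(\bar\rho)\big)F .
\]
Thus $\|R_t\|_2\leq e(t)+C\|F_t\|_\infty\|Y_t\|_2$, with $\int_0^Te(t)^2dt\leq C\gamma^2$. Since $K$ is non-decreasing and Lipschitz, $yY\geq cY^2$. With $\|y\|_{-1}^2=\int y(-\Delta)^{-1}y$, we get
\begin{align*}
\frac12\frac d{dt}\|y_t\|_{-1}^2&\leq-c\|Y_t\|_2^2+\|R_t\|_2\|y_t\|_{-1}\\
&\leq-\frac c2\|Y_t\|_2^2+e(t)^2+C(1+\|F_t\|_\infty^2)\|y_t\|_{-1}^2 .
\end{align*}
By Gronwall's inequality, $\sup_t\|y_t\|_{-1}^2+\iint Y^2\leq C\gamma^2$, where $C$ does not depend on $\gamma$. It follows that $\int_0^T\|R_t\|_2\,dt\leq C\gamma$.

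Consequently, as $\gamma\to0$, the path $z$ tends to $\bar z$ and the right-hand side of \eqref{cost} tends to $I(\bar z)$. For small $\gamma$ and large $N$ we have $\bb Q_N(z^N\in\mc O)=1$, which implies $-\log\bb P_N(z^N\in\mc O)\leq\Ent(\bb Q_N|\bb P_N)$. The lower bound is proved.

Finally, let $I(z_n)\leq\kappa$ for all $n$. By the lower bound, there are $N_n\to\infty$ such that the ball of radius $1/n$ around $z_n$ has probability at least $\exp\{-(\kappa+1/n)N_n^d\}$. The laws conditioned on these balls are tight, so a subsequence of $z_n$ converges. By \eqref{supp}, its limit belongs to $\{I\leq\kappa\}$. The level sets are therefore compact, which completes the proof of Theorem \ref{t1}.

\section{The Replacement Lemma}
\label{s4}
In this section we prove Theorem \ref{tR}. Passing to a subsequence, we may assume that $\av{f\varphi\,\tau_x\phi}$ converges to $\iint\varphi\,m_{t,u}[\phi]$ for all $\varphi$ and $\phi$. For a.e.\ $(t,u)$, the probability $m=m_{t,u}$ is translation invariant and has density $\rho_t(u)$. We must show that it equals $\mu_{\rho_t(u)}$.

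Let $n_x$ be the number of occupied neighbors of $x$, and put $a_x=\eta_xe^{-\beta n_x}$ and $b_x=1-\eta_x$. A change of variables shows that
\begin{equation}
\label{swap}
\mu^N[a_yb_x\,g]=\mu^N[a_xb_y\,g(\eta^{x,y})].
\end{equation}
Let $a_x^\ell$, $b_x^\ell$ be the averages over $x+\Lambda_\ell$. Their sum is at least $e^{-2d\beta}$. We define $q_x^\ell=a_x^\ell/(a_x^\ell+b_x^\ell)$.

\subsection{The one-block estimate}
By \eqref{fisher}, $\av{|\nabla_{x,x+e_i}f|}=O(1/N)$. Hence exchanges have the same Radon--Nikodym derivatives under $m$ as under $\mu^N$, and $m$ satisfies \eqref{swap}. That such a measure is a mixture of Gibbs measures is a result of Georgii \cite{Geo}, and we recall the short argument.

Let $\bar a$, $\bar b$, $\bar\eta$ be the limits of $a_0^\ell$, $b_0^\ell$, $\eta_0^\ell$ given by the ergodic theorem. Take a local $g$ which does not depend on $\eta_0$. Averaging \eqref{swap} over $y$, with $x=0$, we get $m[\bar a\,b_0\,g]=m[\bar b\,a_0\,g]$. This identity extends to all bounded $g$ not depending on $\eta_0$, so we may multiply $g$ by a function of $(\bar a,\bar b)$. When $\bar a,\bar b>0$, it says that $m$ conditioned on $(\bar a,\bar b)$ is a Gibbs measure with $e^\lambda=\bar a/\bar b$. If $\bar a=0$ the configuration is empty, and if $\bar b=0$ it is full. Therefore $m$ is the average of $\mu_{\bar\eta}$, and
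\begin{equation}
\label{1b}
\lim_{\ell\to\infty}\lim_{N\to\infty}\av{f\,|q_x^\ell-q(\eta_x^\ell)|}=0 .
\end{equation}

\subsection{The two-blocks estimate}
By the moving particle lemma, in the form \eqref{mp2} below, and by \eqref{fisher}, we have for every $z$
\begin{equation}
\label{long}
\av{(\nabla_{x,x+z}\sqrt f)^2}\leq C|z|^2/N^2 .
\end{equation}
Fix $x,y$ and let $X=a_y^\ell b_x^\ell-a_x^\ell b_y^\ell$, so that $|q_y^\ell-q_x^\ell|\leq C|X|$. By \eqref{swap}, $\mu^N[fX^2]$ is the average of $\mu^N[a_{x'}b_{y'}\nabla_{x',y'}(fX)]$ over $x'\in x+\Lambda_\ell$ and $y'\in y+\Lambda_\ell$. Denoting by $f'$, $X'$ the values at $\eta^{x',y'}$, we have
\[
f'X'-fX=(\sqrt{f'}-\sqrt f)(\sqrt{f'}X'+\sqrt fX)+\sqrt{ff'}\,(X'-X),
\]
and $|X'-X|\leq C\ell^{-d}$. We apply the Cauchy--Schwarz inequality, absorb $\mu^N[fX^2]$ into the left-hand side, and use \eqref{long}. The result is
\begin{equation}
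\label{2b}
\av{f\,(q^\ell_{x+z}-q_x^\ell)^2}\leq C\ell^{-d}+C(|z|+\ell)^2/N^2 .
\end{equation}

The level sets of $q$ are intervals. By compactness, for each $\delta>0$ there is therefore $C_\delta$ such that
\[
|q(EY)-s|\leq\delta+C_\delta E|q(Y)-s|
\]
for all $s\in[0,1]$ and all random variables $Y$ in $[0,1]$. Apply this to $s=q_x^\ell$ and $Y=\eta^\ell_{x+z}$, with $z$ uniform in $\Lambda_{\epsilon N}$. By {\bf (H)}, $EY-\rho^{[\epsilon]}_t(x/N)\to0$, where $\rho^{[\epsilon]}_t(u)$ is the average of $\rho_t$ over $u+[-\epsilon,\epsilon]^d$. From \eqref{1b} and \eqref{2b} we obtain
\begin{equation}
\label{3b}
\lim_{\epsilon\to0}\limsup_{\ell\to\infty}\limsup_{N\to\infty}\av{f\,|q_x^\ell-q(\rho^{[\epsilon]})|}=0 .
\end{equation}
Hence $q(\bar\eta)=q(\rho_t(u))$ almost surely under $m_{t,u}$. Since $r\mapsto\mu_r$ is affine on each level set of $q$, we conclude that $m_{t,u}=\mu_{\rho_t(u)}$.

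Finally, take $z=\lfloor Nv\rfloor$ in \eqref{2b} and use \eqref{3b}. We get
\[
\iint|q(\rho_t(u+v))-q(\rho_t(u))|^2\leq C|v|^2
\]
for every $v\in\bb R^d$. Thus $q(\rho)\in L^2(0,T;H^1)$, and Theorem \ref{tR} is proved.

\section{The moving particle lemma}
\label{s5}
The obvious path from $\eta$ to $\eta^{x,y}$ shifts a whole line of sites, and it can change the energy by an amount of order $|x-y|$. We avoid this by using jumps of various lengths between sites with the same environment. The resulting bound \eqref{mp2} is due to Spohn and Yau \cite{SY}, and a related argument for random fields appears in \cite{Qua2}. We need a more precise form of it.

A {\em chain} is a sequence $x_0,\dots,x_n$ of distinct, pairwise non-adjacent sites. Its $j$-th {\em link} is $\{x_{j-1},x_j\}$.

\begin{lemma}[Moving particle lemma]
\label{mp}
Let $\mu$ be $\mu^N$ or $\mu_r$. There is a sequence of links $j(1),\dots,j(m)$, with $m\leq Cn$ and depending only on the configuration outside the chain, with the following properties. The exchanges along these links lead through configurations $\eta^{(l)}$ from $\eta^{(0)}=\eta$ to $\eta^{(m)}=\eta^{x_0,x_n}$. For all functions $v_1,\dots,v_n\geq0$ and every event $E$ determined outside the chain,
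\begin{equation}
\label{mp1}
\mu\Big[\1_E\Big(\sum_{l=1}^mv_{j(l)}(\eta^{(l-1)})\Big)^2\Big]\leq Cn\sum_{j=1}^n\mu[\1_Ev_j^2].
\end{equation}
The constant $C$ depends only on $\beta$ and $d$.
\end{lemma}

\begin{proof}
Fix the configuration outside the chain, and call $n_{x_j}\in\{0,\dots,2d\}$ the {\em color} of $j$. We claim that the transposition $(0\;n)$ is a product of transpositions $(j-1\;j)$ in which each link is used at most $C$ times, and each partial product sends all but $C$ indices to indices of the same color.

We argue by induction on the number of colors. Let $0=j_0<\dots<j_k=n$ consist of $n$ and of the indices with the color of $0$. With $t_i=(j_{i-1}\;j_i)$,
\[
(0\;n)=t_1\cdots t_{k-1}\,t_k\,t_{k-1}\cdots t_1,
\]
and only $t_k$ can fail to preserve colors. If $j_i-j_{i-1}\leq2$, then $t_i$ is a product of at most three links. Otherwise, $t_i$ is the conjugate of $(j_{i-1}+1\;\;j_i-1)$ by the two extreme links. The indices strictly between $j_{i-1}$ and $j_i$ have fewer colors, so the induction hypothesis applies to them. Different $t_i$ use different links. Thus one more color at most doubles the bound on the uses of a link, and adds a constant to the number of exceptional indices. The claim follows.

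Up to a constant, $H=-\beta\sum_jn_{x_j}\eta_{x_j}$. Each partial product is therefore a bijection which changes $H$ by at most $C$. Now \eqref{mp1} follows from the Cauchy--Schwarz inequality and a change of variables.
\end{proof}

Any shortest lattice path $\Gamma$ between non-adjacent sites $x$ and $y$ contains a chain from $x$ to $y$ with links of length $2$ or $3$. Each link is a product of at most five exchanges along $\Gamma$. Therefore
\begin{equation}
\label{mp2}
\|\nabla_{x,y}g\|^2\leq C|x-y|\sum_{b\in\Gamma}\|\nabla_bg\|^2 .
\end{equation}

Now let $\omega$ be a closed form. If $\eta'$ is a finite rearrangement of $\eta$, the sum $\omega(\eta\to\eta')$ of $\omega$ along a path of exchanges does not depend on the path. We write $\omega_{x,y}(\eta)=\omega(\eta\to\eta^{x,y})$. In each finite box there is a {\em potential} $F\in L^2$, such that $\nabla_{x,y}F=\omega_{x,y}$ for $x,y$ in the box. One can take $F(\eta)=\omega(\xi\to\eta)$, where $\xi$ is obtained by packing the particles of the box in lexicographic order. By \eqref{mp2},
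\begin{equation}
\label{mp3}
\|\omega_{x,y}\|\leq C|x-y|\,\|\omega\|_r .
\end{equation}

Fix a direction $i$ and let $e=2e_i$. For $0\leq l<k$, let $E_{l,k}$ be the event that $-le$ and $(k-l)e$ are consecutive free sites of the line $\bb Ze$. These events are disjoint. By finite energy, $\mu_r(E_{l,k})\leq Ce^{-ck}$, uniformly for $r$ bounded away from $1$. By \eqref{mp3}, the series
\[
Z_i(\omega)=\sum_{k\geq1}\mu_r\big[\1_{E_{0,k}}\,\eta_0(1-\eta_{ke})\,\omega_{0,ke}\big]
\]
converges for $r<1$, with terms bounded by $Cke^{-ck/2}\|\omega\|_r$.

\begin{lemma}
\label{slope}
Let $r\in\mc P$ and let $\omega$ be closed. There is $p\in\bb R^d$, the {\em slope} of $\omega$, such that
\begin{equation}
\label{sub}
\|\omega_{0,y}-(\eta_0-\eta_y)\,p\cdot y\|=o(|y|)\qquad\text{as }y\to\infty .
\end{equation}
Moreover, $Z_i(\omega)=2q(r)(1-q(r))\,p_i$.
\end{lemma}

\begin{proof}
Let $x^*$ be the empty site closest to $x$, with ties broken lexicographically. The function $U(x,y)=\omega(\eta+\delta_{x^*}\to\eta+\delta_{y^*})$ is covariant under translations, and $U(x,y)+U(y,z)=U(x,z)$. The variable $|x^*-x|$ has exponential tails. By \eqref{mp3}, finite energy and Cauchy--Schwarz, $U(0,e_i)$ is integrable. Let $p_i$ be its mean. Applying the mean ergodic theorem in each direction, we see that $U(0,y)-p\cdot y=o(|y|)$ in $L^1$. When $0$ and $y$ are empty,
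\[
U(0,y)=\omega_{0,y}(\eta+\delta_0)=-\omega_{0,y}(\eta+\delta_y).
\]
Thus \eqref{sub} holds in $L^1$.

Next apply \eqref{mp1} to $v_j=(|\omega_{x_{j-1},x_j}|-a)^+$, on a chain from $0$ to $y$ with links of length $2$ or $3$. Up to translations, there are finitely many such links. Hence $\|(|\omega_{0,y}|/|y|-Ca)^+\|\to0$ as $a\to\infty$, uniformly in $y$. The variables $\omega_{0,y}^2/|y|^2$ are therefore uniformly integrable, and \eqref{sub} holds in $L^2$.

For the last assertion, let $\mc G$ be the $\sigma$-algebra of the sites outside $\bb Ze$. For free sites $x,y\in\bb Ze$ and a potential $F$ in a box containing them,
\[
Y(x,y):=\mu_r[\eta_x(1-\eta_y)\omega_{x,y}|\mc G]=\mu_r[(\eta_y-\eta_x)F|\mc G].
\]
So $Y$ is additive on free sites. On the event that $0$ and $ne$ are free, we have
\[
Y(0,ne)=\sum_{j=0}^{n-1}\tau_{je}Y_0,\qquad Y_0=\sum_k\1_{E_{0,k}}Y(0,ke).
\]
On this event, and up to errors $o(n)$ in $L^1$, $Y(0,ne)$ equals $nZ_i(\omega)$ by the ergodic theorem, and it equals $2nq(1-q)p_i$ by \eqref{sub}. The probability of the event is bounded below, so the two coefficients agree.
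\end{proof}

The form $\alpha^k$ has slope $e_k$. Exact forms have slope $0$, because for them $\omega_{0,y}$ is bounded. By \eqref{mp3}, \eqref{sub} and mixing,
\begin{equation}
\label{lowsig}
r(1-r)|p|^2\leq C\|\omega\|_r^2,
\end{equation}
with $C$ independent of $r$.

\section{The energy estimate}
\label{s6}
In this section we prove Theorem \ref{tE}. Let $\Psi=(\Psi_i)$ be a vector of finite sums of products $\varphi(t,u)\phi(\eta)$, with $\varphi$ continuous and $\phi$ local. Define
\[
\mc L_N(\Psi)=\frac12\sum_i\av{c_{\{x,x+e_i\}}\,(\tau_x\Psi_i)\,N\nabla_{x,x+e_i}f}.
\]
We factor $\nabla_bf$ as the product of the difference and the sum of the two square roots. By Cauchy--Schwarz, \eqref{fisher} and the Replacement Lemma,
\[
\limsup_{N\to\infty}\mc L_N(\Psi)^2\leq4\kappa\iint\|\Psi\|_\rho^2 .
\]
Passing to a subsequence and using the Riesz theorem, we obtain forms $\omega=\omega^{t,u}$ such that
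\begin{equation}
\label{riesz}
\mc L_N(\Psi)\to\iint\langle\omega,\Psi\rangle_\rho,\qquad\iint\|\omega\|_\rho^2\leq4\kappa .
\end{equation}

Consider bonds $b_1,\dots,b_m$, and let $s_x$ be the composition of the exchanges along their translates by $x$. We telescope $f(s_x\eta)-f(\eta)$ and change variables in each term. Then we apply \eqref{riesz} and undo the changes of variables, whose Radon--Nikodym derivatives are the same local functions under $\mu^N$ and $\mu_r$. This gives
\begin{equation}
\label{paths}
\av{\varphi\,(\tau_x\phi)\,N(f\circ s_x-f)}\to\iint\varphi\,\mu_\rho\Big[\phi\sum_l\omega_{b_l}(\eta^{(l-1)})\Big].
\end{equation}
The left-hand side vanishes if $\phi$ is supported on $\{\eta^{(m)}=\eta\}$. Hence $\omega^{t,u}$ is closed for a.e.\ $(t,u)$. The next lemma identifies its slope.

\begin{lemma}
\label{grad}
We have $Z_i(\omega)=2\,\partial_iq(\rho)$ a.e.\ on $\{\rho<1\}$.
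\end{lemma}

\begin{proof}
On the line $x+\bb Ze$, interpolate linearly the values of $\eta$ at the free sites. Let $\phi_x$ be the value at $x$, with $\phi_x=0$ if the line has no free site. Put $y=x-le$ and $z=x+(k-l)e$, and write $\1_{l,k}=\tau_x\1_{E_{l,k}}$. When $\1_{l,k}=1$, we have $\phi_{x+e}-\phi_x=(\eta_z-\eta_y)/k$. For smooth $\varphi$, a summation by parts gives
\begin{equation}
\label{sbp}
\av{f\varphi\,N(\phi_{x+e}-\phi_x)}=-2\av{f\,\partial_i\varphi\,\phi_x}+O(1/N).
\end{equation}
Fix $m$, and let $\zeta=1-\sum_{l<k\leq m}\1_{E_{l,k}}$, which is a local function. Since $\mu_r[\phi_0(1-\zeta)]=q(r)\mu_r[1-\zeta]$, the right-hand side of \eqref{sbp} equals $2\iint\varphi\,\partial_iq(\rho)$, up to an error of at most $C\iint|\partial_i\varphi|\mu_\rho[\zeta]+o(1)$.

We split the left-hand side according to $k$. For $k\leq N/4$, the sites $y,y+e,\dots,z$ form a chain in the torus. Exchanging the free sites $y$ and $z$ preserves $\mu^N$ and $\1_{l,k}$, so the term $(l,k)$ equals
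\[
\frac Nk\av{\varphi\,\1_{l,k}\,\eta_y(1-\eta_z)\nabla_{y,z}f}.
\]
By \eqref{paths}, the terms with $k\leq m$ converge to $\iint\varphi Z_i^m(\omega)$, where $Z_i^m$ is the $m$-th partial sum of $Z_i$. By Cauchy--Schwarz, the square of the sum of the terms with $m<k\leq N/4$ is at most $4\av{f\varphi^2\tau_x\zeta}$ times
\begin{align*}
\sum_{l<k\leq N/4}\frac{N^2}{k^2}\av{\1_{l,k}(\nabla_{y,z}\sqrt f)^2}
&=\sum_{k\leq N/4}\frac{N^2}k\av{\1_{0,k}(\nabla_{x,x+ke}\sqrt f)^2}\\
&\leq CN^2\sum_{l<k\leq N/4}\av{\1_{l,k}(\nabla_{x,x+e}\sqrt f)^2}\leq C .
\end{align*}
Here we used \eqref{mp1}, the disjointness of the events and \eqref{long}. For $k>N/4$ we have $N|\phi_{x+e}-\phi_x|\leq4$, so these terms contribute at most $4\av{f|\varphi|\tau_x\zeta}$. Letting $N\to\infty$, we arrive at
\[
\Big|\iint\varphi\,\big(Z_i^m(\omega)-2\partial_iq(\rho)\big)\Big|^2\leq C\iint(\varphi^2+|\partial_i\varphi|^2)\,\mu_\rho[\zeta].
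\]
By density, this holds for all $\varphi\in L^2(0,T;H^1)$. Take $\varphi=(1-\epsilon-q(\rho))^+\varphi_0$ with $\varphi_0$ smooth. On $\{q(\rho)\leq1-\epsilon\}$, as $m\to\infty$, we have $\mu_\rho[\zeta]\to0$ uniformly and $Z_i^m(\omega)\to Z_i(\omega)$ in $L^2$. Since $\varphi_0$ and $\epsilon>0$ are arbitrary, the lemma follows.
\end{proof}

In a pure phase, Theorem \ref{tC} and \eqref{lowsig} show that a closed form of slope $p$ belongs to $\sum_kp_k\alpha^k+\mc E_r$. By Lemma \ref{slope},
\[
\langle\omega,h_r^i\rangle_r=\sigma(r)p_i=\frac{\sigma(r)}{2q(r)(1-q(r))}\,Z_i(\omega).
\]
The equality of the first and last terms extends to mixtures, because $\sigma$ and $q$ take the same values in the two phases. Hence, by Lemma \ref{grad},
\begin{equation}
\label{fick}
\langle\omega,h_\rho^i\rangle_\rho=\partial_iK(\rho)\qquad\text{a.e.}
\end{equation}
On the set where $\rho$ is $0$ or $1$, both sides vanish a.e. By Bessel's inequality, $|\nabla K(\rho)|^2\leq\sigma(\rho)\|\omega\|_\rho^2$. This is the first assertion of Theorem \ref{tE}.

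Since $A_b$ is antisymmetric, $\mu^N[fc_bA_b]=-\frac12\mu^N[c_bA_b\nabla_bf]$. By \eqref{riesz},
\[
\bb Q_N\Big[\int_0^TN^{1-d}\sum_bc_bA_b\,dt\Big]\to-\iint\sum_kV_k\langle\omega,\Xi^k\rangle_\rho .
\]
Replacing $\Xi^k$ by $h_\rho^k$ costs at most $C(V)\sqrt\kappa\,\delta$, and the second assertion follows from \eqref{fick}.

\section{Closed forms in a pure phase}
\label{s7}
In this section we prove Theorem \ref{tC} and Proposition \ref{pS}. Fix a pure phase $\mu=\mu_r$. Constants may depend on it. The following estimate takes the place of the spectral gap. It says that the factor $L^\varsigma$ in \eqref{wp} can be removed when $D_xG$ varies slowly with $x$. We prove it in the next section.

\begin{theorem}[Poincar\'e inequality]
\label{tP}
Let $G=G_L$ be complex functions with $|G|\leq1$, such that $\|\nabla_{x,y}G\|^2\leq L^{-d-1}|x-y|^2$ for all $x,y\in\Lambda_{6L}$. Then, as $L\to\infty$,
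\[
\big\|G-\mu[G|\mc F_{\Lambda_{3L}^c}]\big\|^2\leq C\sum_{x\in\Lambda_{6L}}\|D_xG\|^2+o(1),
\]
where $C$ depends only on $\mu$.
\end{theorem}

Let $\omega$ be closed. Subtracting a combination of the $\alpha^k$, we may assume that its slope is $0$. We must show that $\omega\in\mc E_r$.

\subsection{A bounded potential}
\begin{lemma}
\label{pot}
For every $\epsilon>0$ there are numbers $M=o(L^{1+d/2})$ and real functions $G=G_L$, $|G|\leq M$, such that for large $L$
\[
\max_{b\subset\Lambda_{3L}}\|\nabla_bG-\omega_b\|\leq\epsilon,\qquad\max_{x\in\Lambda_{3L}}\|D_xG\|\leq CML^{-d/2}.
\]
\end{lemma}

\begin{proof}
Let $F$ be a potential in $\Lambda_{9L}$. By \eqref{sub}, $\theta_L=\max_{x,y\in\Lambda_{9L}}\|\omega_{x,y}\|$ is $o(L)$. The potential gives no control on the creation of a particle, so we first arrange that new particles come from a reservoir.

Among the sites of $\Lambda_{9L}\setminus\Lambda_{7L}$ with even sum of coordinates, let $U$ be the set of free ones. Let $\mc G$ be generated by $U$ and the configuration outside $U$. Given $\mc G$, the variables in $U$ are independent with mean $q=q(r)$. Let $k$ be their sum. For some $c>0$ we have $\mu(|U|\geq cL^d)\to1$. Put $A=\Lambda_{6L}$ and $n=\sum_{x\in A}\eta_x-\lfloor r|A|\rfloor$, so that $\|n\|^2\leq CL^d$. Notice that $U$ does not depend on the configuration in $A$.

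Fix a large $R$ and let $E=\{|U|\geq cL^d,\ |n|\leq3RL^{d/2}\}$. Let $\mc I$ be the set of integers within distance $L^{d/2}$ of $q|U|$, and let $\mathrm{bin}(\cdot)$ be the conditional law of $k$. On $E$, define
\[
w=\frac{\1\{k+n\in\mc I\}}{|\mc I|\,\mathrm{bin}(k)},\qquad\tilde F=\mu[wF|\mc G].
\]
For large $L$ we have $\mu[w|\mc G]=1$, and $w\leq C_R$ by the de Moivre--Laplace theorem. In words, $\tilde F$ is the average of $F$ when the total number $k+n$ is uniform in $\mc I$ and the $k$ particles are placed uniformly in $U$.

For $x,y\in A$ we have on $E$
\begin{equation}
\label{res1}
\nabla_{x,y}\tilde F=\mu[w\,\omega_{x,y}|\mc G].
\end{equation}
Removing a uniformly chosen point from a uniform $k$-subset leaves a uniform $(k-1)$-subset. Hence, if $x\in A$ is empty and both $\eta$ and $\eta+\delta_x$ are in $E$,
\begin{equation}
\label{res2}
D_x\tilde F=\mu\Big[\frac wk\sum_{y\in U}\eta_y\,\omega_{x,y}\Big|\mc G\Big].
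\end{equation}
Since $k\geq c'L^d$ when $w>0$, the norm of \eqref{res2} on this event is at most $C_R\theta_L$.

Choose $M=L^{(d+1)/2}(\theta_L+L^{1/2})^{1/2}$. Then $M=o(L^{1+d/2})$, $L^{d/2}\theta_L=o(M)$ and $M^2\geq L^{d+3/2}$. Let $\vartheta(s)=\min\{1,(2-|s|)^+\}$ and
\[
G_0=\1\{|U|\geq cL^d\}\;\vartheta\Big(\frac n{RL^{d/2}}\Big)\,e^{\mathrm i\tilde F/M},
\]
which is $0$ outside $E$. For large $L$ and $x,y\in A$, Chebyshev's inequality, \eqref{res2}, \eqref{res1} and \eqref{mp3} give
\[
\big\|1-|G_0|\big\|\leq\frac CR,\qquad\|D_xG_0\|\leq\frac C{RL^{d/2}},\qquad\|\nabla_{x,y}G_0\|\leq\frac{C_R|x-y|}M .
\]
Theorem \ref{tP} applies to $G_0$. It shows that
\[
X=G_0\,\overline{\mu[G_0|\mc F_{\Lambda_{3L}^c}]}
\]
satisfies $\|X-1\|\leq C/R$ for large $L$.

We take $G=M\operatorname{Im}X$. The bounds on $|G|$ and $\|D_xG\|$ are immediate. For $b\subset\Lambda_{3L}$,
\[
\nabla_bG=\operatorname{Im}\big\{X\,M(e^{\mathrm i\nabla_b\tilde F/M}-1)\big\}.
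\]
By \eqref{res1}, $\|\1_E(\nabla_b\tilde F-\omega_b)\|\leq(C_R+1)\|\omega_b-\mu[\omega_b|\mc F_A]\|$, which tends to $0$ uniformly in $b$. Also, $M(e^{\mathrm i\omega_b/M}-1)\to\mathrm i\omega_b$ in $L^2$. Therefore
\[
\|\nabla_bG-\omega_b\|\leq\|(X-1)\omega_b\|+o(1).
\]
We have $|X-1|\leq2$, and the variables $\omega_b^2$ are uniformly integrable. The right-hand side is thus less than $\epsilon$ if $R$ is large enough.
\end{proof}

\subsection{The boundary terms}
We now turn $G$ into a local function. Write $G_S=\mu[G|\mc F_S]$. Let $B_z$ consist of $z$ and its neighbors, and let $\partial S=\{z\in S:B_z\not\subset S\}$.

\begin{lemma}
\label{eden}
Let $|G|\leq M$ and let $L$ be large. There is a set $S$, with $\Lambda_L\subset S\subset\Lambda_{2L}$, such that
\[
|\partial S|\leq CL^{d-1},\qquad\sum_{z\in\partial S}\|G_{S\cup B_z}-G_S\|^2\leq CM^2/L .
\]
\end{lemma}

\begin{proof}
Consider a growth process of Eden--Richardson type. It starts from $\Lambda_L$, and it jumps from $S$ to $S\cup B_z$ at rate one for each $z\in\partial S$. Stop it at the time $\tau$ when it leaves $\Lambda_{2L}$, or at time $cL$ if this comes first. In order to leave, it needs successive jumps along a path of $L$ sites. This has probability at most $|\Lambda_L|(2dcL)^L/L!$, so $E\tau\geq cL/2$ for small $c$.

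The function $|S|/|\Lambda_{3L}|+\|G_S\|^2/M^2$ stays in $[0,2]$. By orthogonality of martingale increments, its drift is at least
\[
\frac{|\partial S|}{|\Lambda_{3L}|}+\frac1{M^2}\sum_{z\in\partial S}\|G_{S\cup B_z}-G_S\|^2 .
\]
By Dynkin's formula, this quantity is at most $4/(cL)$ for some $S$ between $\Lambda_L$ and $\Lambda_{2L}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tC}]
Let $J$ be a form orthogonal to $\mc E_r$. We show that $\langle J,\omega\rangle_r=0$. Take $G$ and $S$ from the last two lemmas, and put $g=G_S$. By translation invariance, the identity $\langle J,dg\rangle_r=0$ reads
\begin{equation}
\label{orth}
\sum_b\mu[c_bJ_b\nabla_bg]=0 .
\end{equation}
By the Markov property, flipping a site $z$ commutes with conditioning on any set containing $B_z$. By finite energy, $D_z$ is a bounded operator on $L^2(\mu)$. Thus for $z\in S$,
\[
\|D_zg\|\leq\|D_zG\|+C\|G_{S\cup B_z}-G_S\|,
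\]
where the last term vanishes unless $z\in\partial S$. For $z\notin S$ we have $D_zg=0$. Since $\|\nabla_{x,y}g\|\leq C(\|D_xg\|+\|D_yg\|)$, the bonds that meet $\partial S$ contribute to \eqref{orth} at most
\[
C|\partial S|\,ML^{-d/2}+C|\partial S|^{1/2}ML^{-1/2}\leq CML^{d/2-1}=o(L^d).
\]

Any other bond which meets $S$ is contained in $S\setminus\partial S$. For such a bond, $\nabla_bg=\mu[\nabla_bG|\mc F_S]$, and so
\[
\|\nabla_bg-\omega_b\|\leq\epsilon+\|\omega_b-\mu[\omega_b|\mc F_S]\| .
\]
The last term is bounded. It is at most $\epsilon$ unless $b$ lies within some distance $\ell(\epsilon)$ of $\partial S$, which leaves out $O(L^{d-1})$ bonds. Dividing \eqref{orth} by $|S|$ and letting $L\to\infty$, we obtain $|\langle J,\omega\rangle_r|\leq C\epsilon\|J\|_r$. Since $\epsilon$ is arbitrary, the theorem is proved.
\end{proof}

\subsection{Continuity of the conductivity}
We now prove Proposition \ref{pS}. The bounds $\sigma\asymp r(1-r)$ follow from \eqref{lowsig} and from the choice $g=0$ in \eqref{gk}. They give continuity at $0$ and $1$. As an infimum of continuous functions, $\sigma$ is upper semicontinuous on $\mc P$.

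Let $r_n\to r$ in $\mc P$, along a sequence for which $\sigma(r_n)$ converges. Choose $\omega^n=\alpha^1+dg^n$ with $\|\omega^n\|_{r_n}^2\leq\sigma(r_n)+1/n$. As in \eqref{riesz}, along a subsequence the signed measures $\omega_i^n\mu_{r_n}$ converge weakly to $\omega_i\mu_r$, for a form with $\|\omega\|_r^2\leq\lim\sigma(r_n)$. As in \eqref{paths}, sums along paths of exchanges converge in the same sense. Hence $\omega$ is closed, and each term of $Z_i(\omega^n)$ converges to the corresponding term of $Z_i(\omega)$. The tails of these series are uniformly small. By Lemma \ref{slope}, $\omega$ has slope $e_1$. By Theorem \ref{tC}, $\omega\in\alpha^1+\mc E_r$, so $\sigma(r)\leq\|\omega\|_r^2$. This proves continuity.

For $r\in\bar{\mc P}=\mc P\cup\{0,1\}$ and local $g$, we have $\|\alpha^k+dg-h_r^k\|_r^2=\|\alpha^k+dg\|_r^2-\sigma(r)$, which is continuous in $r$. We can therefore cover $\bar{\mc P}$ by finitely many relatively open sets, on each of which some local function $g^j$ makes this norm less than $\delta/2$. Let $\psi_j$ be a smooth partition of unity on $[0,1]$ whose restriction to $\bar{\mc P}$ is subordinate to the cover. Put $g_k=\sum_j\psi_j(\eta_0^\ell)g^j$. An exchange along a bond modifies $O(\ell^{d-1})$ of the averages $\eta_x^\ell$, each one by $O(\ell^{-d})$. Hence
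\[
dg_k=\sum_j\psi_j(\eta_0^\ell)\,dg^j+O(1/\ell).
\]
Since $\eta_0^\ell\to r$ in $L^2(\mu_r)$ uniformly on $\bar{\mc P}$, the desired bound holds on $\bar{\mc P}$ for large $\ell$. For mixtures it follows by averaging.

\section{The Poincar\'e inequality}
\label{s8}
In this section we prove Theorem \ref{tP}. We may assume that $G$ is real. Let $A=\Lambda_{6L}$, and let $P_s$ be the semigroup of the heat-bath dynamics in $A$. Each site of $A$ is resampled at rate one from its conditional law, and the other sites are frozen. The Dirichlet form is
\[
\mc D(G,G')=\sum_{x\in A}\mu[\gamma_x\,D_xG\,D_xG'],
\]
where $\gamma_x\geq c$ is the conditional variance of $\eta_x$ given the other sites. This dynamics is attractive. Let $N_A=\sum_{x\in A}\eta_x$.

\begin{lemma}
\label{hs}
For every $s\geq0$,
\[
\mc D(G,P_sG)\leq\sum_{x\in A}\mu\big[\gamma_x\,(D_xP_sN_A)\,(D_xG)^2\big].
\]
\end{lemma}

\begin{proof}
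Fix the configuration outside $A$, and let $m$ be the conditional law on the cube $\{0,1\}^A$. Orient each edge $e=(\xi,\xi+\delta_x)$ upwards, and give it the conductance $w_e=m(\xi)m(\xi+\delta_x)/(m(\xi)+m(\xi+\delta_x))$. We regard $DG$ as an element of $\ell^2(w)$. The generator is then $-D^*D$.

For a function $u$ on edges and a two-dimensional face $Q$, let $u(\partial Q)$ be the circulation of $u$ around $Q$. Given weights $k_Q\geq0$, let $\Delta$ be the symmetric operator on $\ell^2(w)$ with quadratic form
\[
m[(D^*u)^2]+\sum_Qk_Q\,u(\partial Q)^2 .
\]
Gradients have no circulation, so $\Delta D=DD^*D$ and $DP_s=e^{-s\Delta}D$.

We choose $k_Q$ so that all cross terms of this form have non-positive coefficients. Two distinct edges interact only if they lie in a common face, which is then unique. Label its corners $00,10,01,11$. For a corner $\xi$, let $k_\xi$ be the product of the conductances of the two sides at $\xi$, divided by $m(\xi)$. The coefficient of $u_eu_{e'}$ is
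\[
\begin{cases}
2(k_\xi-k_Q),&\text{if $e,e'$ meet at $\xi=00$ or $11$},\\
2(k_Q-k_\xi),&\text{if $e,e'$ meet at $\xi=10$ or $01$},\\
-2k_Q,&\text{if $e,e'$ are opposite sides}.
\end{cases}
\]
Birth rates increase and death rates decrease with the configuration. This says exactly that $\max\{k_{00},k_{11}\}\leq\min\{k_{10},k_{01}\}$, and we take $k_Q$ between these two numbers.

Now $e^{-s\Delta}$ is symmetric and has non-negative entries. From $2u_eu_{e'}\leq u_e^2+u_{e'}^2$ we get $\langle u,e^{-s\Delta}u\rangle_w\leq\langle u^2,e^{-s\Delta}1\rangle_w$. Take $u=DG$, and notice that $1=DN_A$.
\end{proof}

Let $t=L^{2\varsigma}$ and $v_x=\int_0^tD_xP_sN_A\,ds\geq0$. Recall that $b_x=1-\eta_x$. The conditional mean of $b_x$ is at least $\gamma_x$. By the spectral theorem and Lemma \ref{hs},
\begin{equation}
\label{weighted}
\|G-P_tG\|^2\leq\int_0^t\mc D(G,P_sG)\,ds\leq\sum_{x\in A}\mu[b_xv_x(D_xG)^2].
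\end{equation}
The weights $v_x$ have bounded mean. In fact, $P_tN_A$ is increasing, so by FKG
\[
\mu[\gamma_xv_x]=\int_0^t\mc D(\eta_x,P_sN_A)\,ds=\Cov_\mu(\eta_x,N_A-P_tN_A)\leq\chi .
\]
Couple the copies of the dynamics by using the same clocks and uniform variables. A disagreement then travels a distance $n$ by time $t$ with probability at most $(Ct/n)^n$. It follows that $v_x\leq Ct^{d+1}$, and that $v_x$ is uniformly within $Ce^{-t}$ of a function $v_x'$ of the sites in $x+\Lambda_{C_1t}$.

Let $\ell=\lfloor L^{1/4}\rfloor$, and divide $A$ into boxes $B$ with sides between $\ell$ and $2\ell$. We claim that there are $C,c>0$ such that the event
\[
E=\Big\{\sum_{x\in B}v_x\leq C|B|\ \text{ and }\ \sum_{x\in B}b_x\geq c|B|\ \text{ for all }B\Big\}
\]
has a complement of probability $O(L^{-j})$ for every $j$. To see this, we use Newman's consequence of the FKG inequality \cite{New}:
\[
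|\Cov_\mu(X,Y)|\leq\sum_{x,y}\|D_xX\|_\infty\|D_yY\|_\infty\Cov_\mu(\eta_x,\eta_y).
\]
Expand the centered moment of order $2k$ of $|B|^{-1}\sum_{x\in B}v_x'$. By {\bf (M)}, a term in which one point is at supremum distance at least $3C_1t$ from all the others is $O(e^{-ct})$. The remaining terms form a fraction $O((t/\ell)^{dk})$ of the total. The moment is therefore $O((t^{3d+2}\ell^{-d})^k)=O(L^{-k/4})$. The same bound holds for $b_x$, and the claim follows from Markov's inequality and a union bound.

On $E$, we compare $D_xG$ with $D_yG$ and average over the empty sites $y\in B$:
\[
\sum_{x\in B}b_xv_x(D_xG)^2\leq C\sum_{y\in B}(D_yG)^2+\frac{Ct^{d+1}}{|B|}\sum_{x,y\in B}b_xb_y(D_yG-D_xG)^2 .
\]
When $x$ and $y$ are empty, $D_yG-D_xG=\nabla_{x,y}G(\eta+\delta_x)$. By finite energy and the hypothesis on $G$, the last terms have total expectation at most $Ct^{d+1}\ell^2/L$, which tends to $0$. The complement of $E$ contributes at most $CL^dt^{d+1}\mu(E^c)\to0$ to \eqref{weighted}. Hence
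\[
\|G-P_tG\|^2\leq C\sum_{x\in A}\|D_xG\|^2+o(1).
\]
Finally, $\mc D(P_tG,P_tG)\leq1/t$. Applying \eqref{wp} to $P_tG$, we get
\[
\big\|P_tG-\mu[P_tG|\mc F_{\Lambda_{3L}^c}]\big\|^2\leq CL^\varsigma/t+\epsilon_{3L}\to0 .
\]
The last two estimates prove Theorem \ref{tP}.

\appendix

\section{Condition {\bf (M)}}
\label{A}
In this appendix we prove Proposition \ref{pM}. By symmetry we may take $\mu=\mu_r$ with $r\geq r_+$. We use the following results.

\begin{itemize}
\item[a)] If $\lambda\neq\lambda_*$ or $\beta<\beta_c$, exponential weak mixing holds: the effect of the boundary condition on a site decays exponentially with its distance to the boundary \cite{Ott}. In particular, covariances decay exponentially.
\item[b)] For attractive systems, exponential weak mixing implies that the heat-bath dynamics on $\bb Z^d$ converges exponentially fast on local functions, uniformly in the initial configuration \cite{MO}.
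\item[c)] For $\beta>\beta_c$, the covariances of $\mu_{r_+}$ decay exponentially. See \cite{CCS} for $d=2$ and \cite{DGR} for $d\geq3$.
\item[d)] For $d=2$, $\beta>\beta_c$ and $\lambda=\lambda_*$, the heat-bath dynamics in a square of side $n$ with occupied boundary has mixing time at most $n^{C\log n}$ \cite{LMST}.
\end{itemize}
By a) and c), only \eqref{wp} needs a proof.

\subsection{The uniqueness region and the planar case}
Let $p(t)$ be the probability that the origin is occupied at time $t$, for the heat-bath dynamics on $\bb Z^d$ started from the full configuration. We first check that
\begin{equation}
\label{decay}
p(t)-r=O(t^{-k})\qquad\text{for every }k .
\end{equation}
If $\lambda\neq\lambda_*$ or $\beta<\beta_c$, this follows from b).

Let $d=2$ and $\mu=\mu_{r_+}$. Tilt $\mu$ by a field $s\geq0$ on the outer boundary of $\Lambda_n$. By GHS and c), the derivative in $s$ of the mean of $\eta_0$ is at most $Ce^{-cn}$. At $s=n$, the boundary is full except with probability $Cne^{-n}$. Thus the mean of $\eta_0$ in $\Lambda_n$ with occupied boundary is at most $r+Ce^{-c'n}$. By attractiveness and d),
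\[
0\leq p(t)-r\leq Ce^{-c'n}+C\exp\{-ct/n^{C\log n}\}.
\]
The choice $n=\lfloor\log^2t\rfloor$ gives \eqref{decay}.

Now let $\eta,\eta'$ have law $\mu$, agree outside $\Lambda_L$, and be conditionally independent inside. Run the coupled heat-bath dynamics in $\Lambda_{2L}$ from both, up to time $t=L^{\varsigma/2}$. By the bound on the speed of disagreements, with probability tending to one the two copies still agree outside $\Lambda_{3L/2}$, and inside this box each one agrees with the dynamics on $\bb Z^d$ with the same initial configuration. In $\Lambda_{3L/2}$, the latter agrees with the dynamics started from the full configuration, except with probability $CL^d(p(t)-r)\to0$. So the two copies coincide at time $t$ with probability tending to one.

By reversibility, $E[(G(\eta(t))-G(\eta))^2]\leq2t\sum_{x\in\Lambda_{2L}}\|D_xG\|^2$, and the same holds for $\eta'$. The left-hand side of \eqref{wp} equals $\frac12E[(G(\eta)-G(\eta'))^2]$, so \eqref{wp} follows.

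\subsection{Low temperatures}
It remains to consider $\mu=\mu_{r_+}$ for $d\geq3$ and large $\beta$. We use the birth and death dynamics of contours studied in \cite{FFG}. A {\em contour} is a connected component of the union of the unit faces which separate neighbors with different values. A contour $\Gamma$ with $|\Gamma|$ faces has weight $e^{-\beta|\Gamma|/2}$, which also bounds the probability that it is present. It is the boundary of a finite set $\operatorname{int}\Gamma$, of size at most $|\Gamma|^2$. Erasing $\Gamma$ means flipping that set, and we denote the result by $\eta^\Gamma$. The number of contours with $n$ faces which touch a given face, or surround a given site, is at most $e^{C_dn}$. For large $\beta$, almost surely all contours are finite and each site is surrounded by finitely many of them.

Let $\mc G$ be generated by the contours not contained in $[-2L,2L]^d$. Given $\mc G$, the other contours form a hard-core gas with the weights above. Let each of them die at rate one, and let each compatible contour be born at a rate equal to its weight. This dynamics is reversible. For large $\beta$ and every $\Gamma$,
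\[
\sum_{\Gamma'\cap\Gamma\neq\emptyset}|\Gamma'|\,e^{-\beta|\Gamma'|/2}\leq|\Gamma|/2 .
\]
By path coupling, the dynamics contracts at rate $1/2$ in the metric given by the total size of the contours on which two configurations differ. Its spectral gap is therefore at least $1/2$ (see \cite[Chapters 13 and 14]{LP}). That is,
\begin{equation}
\label{contour}
\|G-\mu[G|\mc G]\|^2\leq2\sum_{\Gamma\subset[-2L,2L]^d}\mu\big[\1\{\Gamma\text{ is present}\}(G(\eta^\Gamma)-G(\eta))^2\big].
\end{equation}

The contours with more than $n$ faces contribute at most $CL^de^{-\beta n/4}$. For the others, flip the sites of $\operatorname{int}\Gamma$ one at a time, in lexicographic order. The set not yet flipped is the intersection of $\operatorname{int}\Gamma$ with a lexicographic half-space. Its boundary has at most $|\Gamma|$ faces, because on each line parallel to an axis the number of intervals does not increase. So no intermediate configuration has more disagreeing bonds than $\eta$. By Cauchy--Schwarz and a change of variables, the term $\Gamma$ in \eqref{contour} is at most $|\Gamma|^2\sum_{x\in\operatorname{int}\Gamma}\|D_xG\|^2$. Hence
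\[
\|G-\mu[G|\mc G]\|^2\leq e^{C_d'n}\sum_{x\in\Lambda_{2L}}\|D_xG\|^2+CL^de^{-\beta n/4},
\]
where $C_d'$ does not depend on $\beta$. Take $n=\lfloor(\varsigma/C_d')\log L\rfloor$. The last term tends to $0$ if $\beta>4dC_d'/\varsigma$.

Finally, $\mu[G|\mc G]$ coincides with an $\mc F_{\Lambda_L^c}$-measurable function bounded by $1$, unless some contour joins $[-L-1,L+1]^d$ to the complement of $[-2L,2L]^d$. The probability of this event tends to $0$, and \eqref{wp} follows.

\end{document}
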